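\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Continuous selections and weakly infinite-dimensional spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Valov's selection characterization of paracompact finite $C$-spaces is sharpened to a characterization of each value of Borst's transfinite dimension $\dim_C$. We then show that the selection theorem does not extend to weakly infinite-dimensional spaces. To this end we construct a weakly infinite-dimensional compact metric space whose square is strongly infinite-dimensional. In particular, a weakly infinite-dimensional compactum need not have property $C$.
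\end{abstract}

\maketitle

\section{Introduction}

Uspenskij \cite{us} characterized paracompact $C$-spaces by means of continuous selections, and Valov \cite[Theorem 1.1]{va} did the same for the finite $C$-spaces of Borst \cite{b2}. According to Valov's theorem, a paracompact space $X$ is a finite $C$-space if and only if every aspherical sequence of strongly lower semi-continuous maps on $X$ has a member admitting a continuous selection. The strongest version known to us is due to Gutev \cite{gu}, who used a weaker notion of asphericity and also treated $C$-spaces and finite-dimensional spaces.

These results leave two questions open. How soon does a selection appear when $X$ is infinite-dimensional? And does the theorem hold for all spaces which are weakly infinite-dimensional in the sense of Smirnov? For compacta (that is, compact metrizable spaces) the second question is the old problem of whether weak infinite-dimensionality implies property $C$. It is closely tied to Pasynkov's problem of whether a product of two weakly infinite-dimensional compacta is weakly infinite-dimensional; both are discussed in the introduction of \cite{va}. We answer the first question and solve both problems in the negative.

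We fix some terminology. All spaces are Tychonoff, and $2^Y$ is the family of nonempty subsets of $Y$. A map $\phi\colon X\to2^Y$ is \emph{strongly lsc} if $\{x:K\subset\phi(x)\}$ is open for each compact $K\subset Y$. Maps with an open graph have this property. Following \cite{gu}, we call a finite or infinite sequence $\phi_1,\phi_2,\dots$ \emph{aspherical} if, for all $n$ and $x$, we have $\phi_n(x)\subset\phi_{n+1}(x)$ and every map of the $(n-1)$-sphere into $\phi_n(x)$ is null-homotopic in $\phi_{n+1}(x)$. Let $\mathcal S(X,Y)$ consist of the empty sequence and all finite aspherical sequences of strongly lsc maps $X\to2^Y$ whose last member has no continuous selection. This is a tree, and the sequences of open-graph maps form a subtree $\mathcal S_0(X,Y)$. The rank $\rk$ of a tree and the dimension $\dim_C$ are recalled in Section 2.

\begin{theorem}\label{A}
For a nonempty paracompact space $X$ and an ordinal $\alpha$ the following are equivalent:
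\begin{enumerate}
\item[(a)] $\dim_CX\le\alpha$;
\item[(b)] $\rk\mathcal S(X,Y)\le\alpha$ for every space $Y$;
\item[(c)] $\rk\mathcal S_0(X,\R^{\N\times\N})\le\alpha$.
\end{enumerate}
\end{theorem}

Valov's theorem is the assertion that (a) holds for some $\alpha$ exactly when these trees have no infinite branches. Gutev's finite-dimensional theorem is the case $\alpha<\omega$. The first new case says that $\dim_CX\le\omega$ if and only if the index of a member with a selection can be bounded in terms of $\phi_1$ alone.

One would like to replace $\dim_C$ in Theorem \ref{A} by Borst's transfinite covering dimension \cite{b1}, which classifies weakly infinite-dimensional compacta. Our main result shows that this fails at the first infinite level, and that no member of the sequence need have a selection at all.

\begin{theorem}\label{B}
There exists a compactum $X$ with the following properties:
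\begin{enumerate}
\item[(a)] $X$ is weakly infinite-dimensional; moreover, it is an $m$-$C$-space for every $m$;
\item[(b)] for every pair of disjoint closed sets in $X$ there is $k$ such that this pair, together with any $k$ further pairs, forms an inessential family;
\item[(c)] $X\times X$ is strongly infinite-dimensional;
\item[(d)] $X$ is not a $C$-space, and there is an infinite aspherical sequence of open-graph maps $X\to2^{\R^{\N\times\N}}$ none of which has a continuous selection.
\end{enumerate}
\end{theorem}

Condition (b) means that the transfinite covering dimension of $X$ is at most $\omega$. This is optimal, because finite-dimensional compacta are $C$-spaces \cite{ag}.

Noncompact counterexamples to the product problem were known: van Mill and Pol \cite{mp} found a complete $C$-space with a strongly infinite-dimensional square. Pol's compactum \cite{po} is weakly infinite-dimensional and not countable-dimensional, but it has property $C$. We recall that a weakly infinite-dimensional compactum without property $C$ was announced by Borst in an unpublished preprint around 2005. We have not seen that preprint and know of no published proof; later papers, such as \cite{st}, treat the problem as open.

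Section 2 contains definitions and a lemma of Borsuk--Ulam type. Theorem \ref{A} is proved in Section 3, by keeping track of ordinals in the cone construction of Uspenskij and Gutev. In Section 4 we obtain $X$ by removing thin neighborhoods of intersections of partitions from an infinite product. Different families of pairs are treated at different levels of one function, a device which goes back to Rubin, Schori and Walsh \cite{rsw}. The point here is that such disjoint neighborhoods can all be avoided using a single finite group of signs. Theorem \ref{B} is proved in Section 5, and some consequences are collected in Section 6.

\section{Some preliminary results}

A \emph{$C$-refinement} of a finite or infinite sequence $\{\U_n\}$ of open covers of $X$ is a sequence $\{\mathcal V_n\}$ of disjoint open families such that $\mathcal V_n$ refines $\U_n$ and $\bigcup_n\mathcal V_n$ covers $X$. A paracompact space is a \emph{$C$-space} if every infinite sequence of open covers has a $C$-refinement. It is an \emph{$m$-$C$-space} \cite{fe} if this holds for covers with at most $m$ members. It is a \emph{finite $C$-space} if every infinite sequence of finite open covers has a finite initial segment with a $C$-refinement. For compacta, finite $C$-spaces and $C$-spaces coincide.

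A closed set $\Pi$ is a \emph{partition} between $A$ and $B$ if its complement is the union of two disjoint open sets containing $A$ and $B$, respectively. A family of pairs of disjoint closed sets is \emph{inessential} if there are partitions between its pairs with empty intersection. A compactum is \emph{weakly infinite-dimensional} if every infinite sequence of such pairs is inessential, and \emph{strongly infinite-dimensional} otherwise.

A \emph{tree} is a nonempty set of finite sequences which is closed under taking initial segments. If it has no infinite branch, put $\rk t=\sup(\rk t'+1)$, where $t'$ runs over the one-term extensions of $t$ in the tree. The rank of the tree is then the rank of the empty sequence. A tree with an infinite branch has rank $\infty$. If one tree maps into another with lengths and initial segments preserved, then the rank of the first is at most that of the second.

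Let $\mathcal C(X)$ be the tree of finite sequences of finite open covers of $X$ having no $C$-refinement. Then $\dim_CX=\rk\mathcal C(X)$, so $X$ is a finite $C$-space exactly when $\dim_CX\ne\infty$. (Borst \cite{b2} uses finite sets of covers. This makes no difference, since a repeated cover can be changed by adding a superfluous member.)

We shall use two known facts.

\begin{proposition}\label{known}
{\rm(a) \cite[Theorem 2.4]{va}} In a paracompact finite $C$-space every infinite sequence of open covers has a finite initial segment with a $C$-refinement.

{\rm(b) \cite{hy}} If a paracompact space admits a closed map onto a $C$-space with all fibers $C$-spaces, then it is a $C$-space. In particular, the square of a compact $C$-space is a $C$-space.
\end{proposition}

The following notation is kept throughout the paper. For $a\in\N$ put $d_a=a4^a$, and let $S_a$ be the unit sphere of $\R^{d_a+1}$. Let
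\[
T_L=S_1\times\dots\times S_L,\qquad G_L=\{1,-1\}^L,\qquad\Gamma_L=G_L\times G_L.
\]
The group $G_L$ acts freely on $T_L$ by changing signs, and $\Gamma_L$ acts freely on $T_L\times T_L$. For $i\le L$, the projections $T_L\to T_i$ and $\Gamma_L\to\Gamma_i$ are denoted by a superscript $(i)$. Identity elements are denoted by $e$.

For $n\le L$ let $D=\prod_{i=1}^n[-1,1]^{\Gamma_i}$. A point $z\in D$ is a sequence of functions $z_i\colon\Gamma_i\to[-1,1]$. The group $\Gamma_L$ acts on $D$ by $(\gamma z)_i(\delta)=z_i(\gamma^{(i)}\delta)$, and diagonally on
\[
M=T_L\times T_L\times D.
\]
The next lemma is proved by a characteristic class computation of a standard kind; compare \cite{fh}.

\begin{lemma}\label{BU}
Let $\Psi_1,\dots,\Psi_n\colon M\to\R$ be continuous, and suppose that $z_i(e)\Psi_i(v,v',z)>0$ whenever $|z_i(e)|=1$. Then there is a $\Gamma_L$-orbit on which all the $\Psi_i$ vanish.
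\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma_L$, and let $\Gamma$ act on $\R^\Gamma$ by translations. Define equivariant maps $\Phi_i\colon M\to\R^\Gamma$ by $\Phi_i(p)(\gamma)=\Psi_i(\gamma p)$. We need a zero of $\Phi=(\Phi_1,\dots,\Phi_n)$.

We have $\R^\Gamma=\R^{\Gamma_i}\oplus W_i$, where $W_i$ is spanned by the characters which do not factor through $\Gamma_i$. The projection onto $\R^{\Gamma_i}$ is averaging over the fibers of $\Gamma\to\Gamma_i$. Put $V=\bigoplus_{i\le n}\R^{\Gamma_i}$ and $W=\bigoplus_{i\le n}W_i$. Then $\Phi$ maps $M$ into $V\oplus W$, and $D$ is the unit ball of the maximum norm on $V$.

Let $z\in\partial D$, say $|z_i(\delta)|=1$. If $\gamma^{(i)}=\delta$, then $(\gamma z)_i(e)=z_i(\delta)$, so $\Phi_i(v,v',z)(\gamma)$ has the sign of $z_i(\delta)$. The average over all such $\gamma$ has the same sign. Hence the linear homotopy from $\Phi$ to the map $(v,v',z)\mapsto(z,0)$, which is equivariant, has no zeros with $z\in\partial D$.

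Let $\xi$ and $\eta$ be the vector bundles associated with $V$ and $W$ over
\[
B=(T_L\times T_L)/\Gamma=\prod_{a\le L}(\R P^{d_a}\times\R P^{d_a}).
\]
Then $M/\Gamma$ is the disc bundle $D(\xi)$, and $\Phi$ gives a section of the pullback of $\xi\oplus\eta$ which does not vanish on the sphere bundle $S(\xi)$. Consider its relative mod $2$ Euler class, that is, the pullback of the Thom class to $H^*(D(\xi),S(\xi);\Z_2)$. By the homotopy above, it equals the product of the Thom class of $\xi$ and the top Stiefel--Whitney class $w(\eta)$. If $\Phi$ had no zeros, this product would vanish, and the Thom isomorphism would give $w(\eta)=0$ (see \cite{ms}). So it suffices to show that $w(\eta)\ne0$.

The ring $H^*(B;\Z_2)$ is the quotient of $\Z_2[x_1,\dots,x_{2L}]$ by the monomials $x_{2a-1}^{d_a+1}$ and $x_{2a}^{d_a+1}$, where $x_{2a-1},x_{2a}$ come from the two copies of $\R P^{d_a}$. Characters of $\Gamma$ correspond to sets $C\subset\{1,\dots,2L\}$. The line bundle of $C$ has first Stiefel--Whitney class $\sum_{c\in C}x_c$, and the character factors through $\Gamma_i$ if and only if $C\subset\{1,\dots,2i\}$. Thus
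\[
w(\eta)=\prod_{i=1}^n\ \prod_{\max C>2i}\ \sum_{c\in C}x_c .
\]
In the lexicographic order with $x_{2L}>\dots>x_1$, the leading monomial of this polynomial is the product of the variables $x_{\max C}$. For $c\in\{2a-1,2a\}$ there are $2^{c-1}<4^a$ sets with maximum $c$, and fewer than $a$ indices $i$ with $2i<c$. So the exponent of $x_c$ in the leading monomial is less than $d_a$. This monomial survives in the quotient, and $w(\eta)\ne0$.
\end{proof}

\section{Proof of Theorem \ref{A}}

$(a)\Rightarrow(b)$. Fix $Y$. By recursion on $n$, we assign to every aspherical sequence $(\phi_1,\dots,\phi_n)$ of strongly lsc maps a locally finite open cover $\U_n=\{U_\lambda:\lambda\in\Lambda_n\}$ of $X$ and a continuous map $g_n\colon K_n\to Y$ with
\begin{equation}\label{carry}
g_n(P_n(x))\subset\phi_n(x)\quad\text{for all }x\in X.
\end{equation}
Here $\U_1,\dots,\U_{n-1}$ are the covers assigned to the initial segments, and the index sets are disjoint. The complex $P_n(x)$ is the join of the $n$ nonempty finite sets $\{\lambda\in\Lambda_k:x\in\overline{U_\lambda}\}$, $k\le n$, and $K_n=\bigcup_xP_n(x)$ has the Whitehead topology. We start with $K_0=P_0(x)=\emptyset$.

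Suppose this is done for $n$ and that $\phi_{n+1}$ is given. For $n\ge1$ the complex $P_n(x)$ is homotopy equivalent to a finite wedge of $(n-1)$-spheres or to a point. By asphericity, $g_n|P_n(x)$ extends to a map $c_x$ of the cone over $P_n(x)$ into $\phi_{n+1}(x)$. For $n=0$ the cone is a point, which we send anywhere in $\phi_1(x)$. Choose a neighborhood $O_x$ of $x$ such that, for all $x'\in O_x$, we have $P_n(x')\subset P_n(x)$ and the compact image of $c_x$ lies in $\phi_{n+1}(x')$. Take a locally finite open cover $\U_{n+1}$ with each $\overline{U_\lambda}$ contained in some $O_{x(\lambda)}$. The link of $\lambda\in\Lambda_{n+1}$ in $K_{n+1}$ lies in $P_n(x(\lambda))$. So we may extend $g_n$ over the star of $\lambda$ by means of $c_{x(\lambda)}$. The resulting map $g_{n+1}$ satisfies \eqref{carry}.

Suppose $(\U_1,\dots,\U_n)$ has a $C$-refinement. We may index its members as $V_\lambda\subset U_\lambda$. Let $\{h_\lambda\}$ be a partition of unity subordinated to this cover. Then $h(x)=\sum h_\lambda(x)\lambda$ defines a continuous map into $K_n$ with $h(x)\in P_n(x)$, and $g_n\circ h$ is a selection for $\phi_n$. Hence the covers assigned to a member of $\mathcal S(X,Y)$ have no $C$-refinement.

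It remains to make the covers finite. By (a), $X$ is a finite $C$-space. Given an open cover $\U$, apply Proposition \ref{known}(a) to the constant sequence $\U,\U,\dots$. We get finitely many disjoint open families which refine $\U$ and together cover $X$. Their unions form a finite cover $\U^*$. Any disjoint open family refining $\U^*$ can be split into a disjoint open family which refines $\U$ and has the same union. Therefore $(\phi_1,\dots,\phi_n)\mapsto(\U_1^*,\dots,\U_n^*)$ maps $\mathcal S(X,Y)$ into $\mathcal C(X)$, preserving lengths and initial segments. This gives (b).

\smallskip
$(b)\Rightarrow(c)$ holds because $\mathcal S_0(X,Y)\subset\mathcal S(X,Y)$.

\smallskip
$(c)\Rightarrow(a)$. Fix an enumeration of each finite open cover. Let $(\U_1,\dots,\U_n)\in\mathcal C(X)$, where $\U_k=\{U_{k,1},\dots,U_{k,q_k}\}$. Put
\[
W_{k,i}=\{y\in\R^{\N\times\N}:y_{k,i}>y_{k,i'}\text{ for all }i'\le q_k,\ i'\ne i\},
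\]
\[
\phi_l(x)=\bigcup\{W_{k,i}:k\le l,\ x\in U_{k,i}\},\qquad l\le n.
\]
Each $\phi_l$ has an open graph and depends only on $\U_1,\dots,\U_l$. The set $\phi_l(x)$ is contractible in $\phi_{l+1}(x)$. Indeed, take $i$ with $x\in U_{l+1,i}$. Moving only the $(l+1)$-st row, we deform $\phi_l(x)$ within itself into the convex set $W_{l+1,i}\subset\phi_{l+1}(x)$.

If $f$ were a continuous selection for $\phi_n$, the families $\{U_{k,i}\cap f^{-1}(W_{k,i}):i\le q_k\}$, $k\le n$, would form a $C$-refinement. So we have mapped $\mathcal C(X)$ into $\mathcal S_0(X,\R^{\N\times\N})$, preserving lengths and initial segments, and (a) follows. \qed

\section{Construction of weakly infinite-dimensional compacta}

Let $E_1,E_2,\dots$ be finite-dimensional normed spaces. Let $Y_i\subset E_i$ be nonempty compact sets, and let $Q_i$ be the closed $1$-neighborhood of $Y_i$. The products $Y=\prod Y_i$, $Q=\prod Q_i$ and $E=\prod E_i$ carry the product topology. The quantity $\|y\|=\sup_i\|y_i\|$ is used only to measure displacements.

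\begin{proposition}\label{main}
There is a compactum $X\subset Q$ which satisfies conditions {\rm(a)} and {\rm(b)} of Theorem \ref{B} and has the following property.

$(*)$ For every neighborhood $U$ of $X$ in $Q$ and all sufficiently large $L$ there is a continuous map $H\colon Y\times T_L\to Q$ such that, for all $y\in Y$ and $v\in T_L$, we have $\|H(y,v)-y\|\le1$, and $H(y,gv)\in U$ for more than half of the elements $g\in G_L$.
\end{proposition}

We first introduce the objects used in the construction. Divide $\N$ into consecutive intervals $I_1,I_2,\dots$ with $|I_j|=2j+1$. Put
\[
\Sigma_j=\prod_{a\in I_j}S_a\subset\R^{N_j},\qquad N_j=\sum_{a\in I_j}(d_a+1),\qquad k_j=(j+1)^2N_j.
\]
The group $G[j]=\{1,-1\}^{I_j}$ acts freely on $\Sigma_j$. For each $j$ choose linear functionals $\ell_1,\dots,\ell_{k_j}$ on $\R^{N_j}$, any $N_j$ of which are independent. A nonzero vector is annihilated by fewer than $N_j$ of them. Hence, given $j+1$ distinct points, some $\ell_r$ is injective on them. By compactness there is $\mu_j>0$ with the following property.
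\begin{equation}\label{sep}
\parbox{0.85\textwidth}{For every $v\in\Sigma_j$ and any $j+1$ distinct elements $g\in G[j]$, there is $r$ such that the $j+1$ numbers $\ell_r(gv)$ differ pairwise by at least $\mu_j$.}
\end{equation}

Fix bases of the spaces $E_i$. By a \emph{polynomial} we mean a polynomial on $E$ in finitely many coordinates with rational coefficients. Polynomials are dense in $C(Q)$. List them as $f_1,f_2,\dots$, with each one occurring infinitely often.

A \emph{datum of type $j$} is an array $(p_{r,b})$ of polynomials, where $1\le r\le k_j$ and $1\le b\le j$. Enumerate the data of all types by $s=1,2,\dots$, and let $j(s)$ be the type of the $s$-th datum. Choose pairwise disjoint intervals
\[
J_s=[c_s-3\kappa_s,\,c_s+3\kappa_s]\subset(0,1),\qquad\kappa_s>0.
\]
The polynomial $f_{j(s)}$ and the entries $p_{r,b}$ of the $s$-th datum depend only on a finite subproduct $F_s=E_1\times\dots\times E_q$. Apply Sard's theorem to every subfamily of the array. We obtain \emph{levels} $c_{r,b}\in(0,1)$, depending on $s$, such that at each point of $F_s$ the differentials of those $p_{r,b}$ which take the value $c_{r,b}$ there are linearly independent. Define $\Delta_s\colon E\to\R$ by
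\[
\Delta_s(y)=\max\Bigl\{|f_{j(s)}(y)-c_s|,\ \max_r\min_b|p_{r,b}(y)-c_{r,b}|\Bigr\}.
\]
Let $\lambda_s$ be a common Lipschitz constant for $f_{j(s)}$ and $\Delta_s$ on $Q$ with respect to $\|\cdot\|$.

\begin{lemma}\label{push}
Fix $s$ and put $j=j(s)$. For every $\varepsilon>0$ there are $\rho\in(0,\kappa_s)$ and a continuous map $h\colon E\times\Sigma_j\to E$ such that, for all $y\in Q$ and $v\in\Sigma_j$:
\begin{enumerate}
\item[(i)] $\|h(y,v)-y\|\le\varepsilon$;
\item[(ii)] $h(y,v)=y$ if $|f_j(y)-c_s|\ge2\kappa_s$;
\item[(iii)] $\Delta_s(h(y,gv))<2\rho$ for at most $j$ elements $g\in G[j]$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are smooth vector fields $\zeta_1,\dots,\zeta_{k_j}$ on $F_s$ such that
\begin{equation}\label{fields}
dp_{r,b}(\zeta_{r'})=\delta_{rr'}\quad\text{at every point where }p_{r,b}=c_{r,b}.
\end{equation}
Indeed, near a given point only those $p_{r,b}$ which attain their levels at that point are involved, and their differentials are independent. So local solutions exist, and they can be glued by a partition of unity.

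Let $\theta\colon\R\to[0,1]$ be continuous, equal to $1$ on $[-\kappa_s,\kappa_s]$ and to $0$ outside $(-2\kappa_s,2\kappa_s)$. For $\tau>0$ put
\[
h(y,v)=y+\tau\,\theta(f_j(y)-c_s)\sum_r\ell_r(v)\zeta_r(y),
\]
where only the coordinates in $F_s$ are changed. Then (ii) holds, and so does (i) if $\tau$ is small. The $O$-estimates below are uniform in $y\in Q$ and $v\in\Sigma_j$.

Suppose that $\Delta_s(h(y,gv))=0$ for $j+1$ distinct elements $g$. Then $f_j(y)-c_s=O(\tau)$, so $\theta(f_j(y)-c_s)=1$ if $\tau$ is small. Take $r$ as in \eqref{sep}. For each of these $j+1$ elements, $h(y,gv)$ lies in one of the $j$ sets $\{p_{r,b}=c_{r,b}\}$, $b\le j$. Hence, for two different elements $g,g'$, the points $y'=h(y,gv)$ and $y''=h(y,g'v)$ lie in the same set. We have $\zeta_{r'}(y)=\zeta_{r'}(y')+O(\tau)$ for all $r'$. So Taylor's formula at $y'$ and \eqref{fields} give
\[
0=p_{r,b}(y'')-p_{r,b}(y')=\tau\bigl(\ell_r(g'v)-\ell_r(gv)\bigr)+O(\tau^2).
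\]
For small $\tau$ this contradicts \eqref{sep}.

Fix such a $\tau$. For each $(j+1)$-element set $A\subset G[j]$, the continuous function $\max_{g\in A}\Delta_s(h(y,gv))$ is positive on the compactum $Q\times\Sigma_j$. Thus (iii) holds for all sufficiently small $\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Apply Lemma \ref{push} successively for $s=1,2,\dots$ to obtain $h_s$ and $\rho_s$, using numbers $\varepsilon_s$ so small that
\begin{equation}\label{small}
\varepsilon_s\le2^{-s},\qquad\lambda_t\varepsilon_s\le2^{-s}\kappa_t\ \ (t\le s),\qquad\lambda_t\varepsilon_s\le2^{-s}\rho_t\ \ (t<s).
\end{equation}
Define
\[
X=\{y\in Q:\Delta_s(y)\ge\rho_s\text{ for all }s\}.
\]
This is a compactum on which no $\Delta_s$ has a zero.

\smallskip\noindent
{\em Claim 1. $X$ satisfies condition {\rm(b)} of Theorem \ref{B}.}

Given disjoint closed sets $A,B\subset X$, choose $j$ with $f_j<0$ on $A$ and $f_j>1$ on $B$. We show that $k=k_j$ works. For any pairs $(A_r,B_r)$, $r\le k_j$, choose polynomials $p_r$ with $p_r<0$ on $A_r$ and $p_r>1$ on $B_r$. Let $s$ be the datum of type $j$ with $p_{r,b}=p_r$ for all $b$. The sets $X\cap\{f_j=c_s\}$ and $X\cap\{p_r=c_{r,1}\}$ are partitions between the respective pairs. Their intersection is empty, since $\Delta_s$ vanishes on it. In particular, $X$ is weakly infinite-dimensional.

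\smallskip\noindent
{\em Claim 2. $X$ is an $m$-$C$-space for every $m$.}

For an open cover $\{U_1,\dots,U_m\}$ of $X$ (repetitions allowed), choose polynomials $p_1,\dots,p_m$ such that $p_b<0$ on $X\setminus U_b$ and the sets $\{p_b>1\}$ cover $X$. For any levels $t_1,\dots,t_m\in(0,1)$, the sets
\[
\{x\in X:p_b(x)>t_b,\ p_{b'}(x)<t_{b'}\text{ for }b'<b\},\qquad b\le m,
\]
form a disjoint open family refining the cover. A point of $X$ missed by this family satisfies $p_b(x)=t_b$ for some $b$.

Now let $\U_1,\U_2,\dots$ be such covers, with polynomials chosen for each. Write the polynomials of $\U_1$ as $f_{j_1},\dots,f_{j_m}$ with all $j_b\ge m$. To each $b\le m$ allot $k_{j_b}$ of the other covers, using no cover twice. Their polynomials are the rows of an array. Extending the rows arbitrarily to length $j_b$, we get a datum $s_b$ of type $j_b$.

Form the disjoint families as above. For $\U_1$ use the levels $c_{s_1},\dots,c_{s_m}$, and for the covers allotted to $b$ use the levels of the datum $s_b$. Suppose $x\in X$ is missed by all these families. Then $f_{j_b}(x)=c_{s_b}$ for some $b$, and in each row of the datum $s_b$ some polynomial attains its level at $x$. So $\Delta_{s_b}(x)=0$, which is impossible.

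\smallskip\noindent
{\em Claim 3. $X$ has property $(*)$.}

By compactness there is $N$ such that $U$ contains every $y\in Q$ with $\Delta_s(y)\ge\rho_s$ for all $s\le N$. Let $L$ be so large that $I_{j(s)}\subset\{1,\dots,L\}$ for all $s\le N$. Denote by $v[j]\in\Sigma_j$ the part of $v\in T_L$ with indices in $I_j$. For $y\in Y$ put
\[
y^0=y,\qquad y^s=h_s(y^{s-1},v[j(s)]),\qquad H(y,v)=y^N.
\]
By induction and \eqref{small}, $\|y^s-y\|\le\sum_{t\le s}2^{-t}<1$, so all $y^s$ lie in $Q$. Clearly $H$ is continuous.

Call the step $s\le N$ \emph{active} if $|f_{j(s)}(y^{s-1})-c_s|<2\kappa_s$, and \emph{bad} if $\Delta_s(y^s)<2\rho_s$. An inactive step does not move the point, by (ii), and is not bad, since $\rho_s<\kappa_s$. If no step is bad, then by \eqref{small}
\[
\Delta_s(y^N)\ge2\rho_s-\sum_{t>s}\lambda_s\varepsilon_t\ge\rho_s\qquad(s\le N),
\]
so $H(y,v)\in U$.

At most one step of each type is active. Indeed, if $s$ is active and has type $j$, then for all $t\ge s$
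\[
|f_j(y^t)-c_s|<2\kappa_s+\sum_{t'\ge s}\lambda_s\varepsilon_{t'}\le3\kappa_s.
\]
So $f_j(y^t)$ stays in $J_s$, whereas an active step $s'>s$ of type $j$ would require $f_j(y^{s'-1})\in J_{s'}$.

Now fix $y$ and $v$, and consider the trajectories of $(y,gv)$ for $g\in G_L$. Fix a type $j$ occurring among the first $N$ steps. Fix all coordinates of $g$ outside $I_j$, and let the remaining ones run through the $2^{2j+1}$ elements of $G[j]$. Before its first active step of type $j$, the trajectory does not depend on these remaining coordinates. So there are two cases. Either none of these trajectories has an active step of type $j$, or they all have the same unique active step $s$ of type $j$ and the same point $y^{s-1}$. In the second case, by (iii), the step $s$ is bad for at most $j$ of them.

Consequently, the proportion of $g\in G_L$ having a bad step of type $j$ is at most $j2^{-2j-1}$. The proportion having any bad step is at most
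\[
\sum_{j\ge1}j2^{-2j-1}=\frac29<\frac12 .
\]
This proves $(*)$.
\end{proof}

\section{Proof of Theorem \ref{B}}

We apply Proposition \ref{main} to spaces which contain both the points of $T_i$ and functions on $T_i$. The essential family in $X\times X$ is obtained by evaluating a function from the first factor at a point from the second.

Let $V_i=\prod_{a\le i}\R^{d_a+1}\supset T_i$. Let $P_i$ be the finite-dimensional space of functions on $V_i$ which are affine in each of the $i$ vector variables. For $w\in T_i$ and $z\colon\Gamma_i\to[-1,1]$ define elements of $P_i$ by
\[
K_w(w')=\prod_{a\le i}\frac{1+\langle w_a,w'_a\rangle}2,\qquad R_i(w,z)=\sum_{h\in G_i}z(h,e)K_{hw}.
\]
The number $K_{hw}(w)$ equals $1$ for $h=e$ and $0$ otherwise. Hence
\begin{equation}\label{eval}
R_i(w,z)(w)=z(e).
\end{equation}
Moreover, for $(g,g')\in\Gamma_i$,
\begin{equation}\label{inv}
R_i\bigl(gw,(g,g')z\bigr)=\sum_hz(gh,g')K_{ghw}=\sum_hz(h,g')K_{hw},
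\end{equation}
which does not depend on $g$.

Put $E_i=P_i\times V_i$. Let $Y_i\subset E_i$ be the compact set of all points $(R_i(w,z),0)$ and $(0,w)$, with $w$ and $z$ as above. It contains the origin. Define $u_i\colon E_i\times E_i\to\R$ by
\[
u_i\bigl((p,w),(p',w')\bigr)=p(w').
\]
Take any norm on $E_i$ and multiply it by a large constant. We can thus arrange that $u_i$ changes by at most $1/2$ when its two arguments, taken in $Y_i$, are each moved a distance at most $1$. Let $X\subset Q$ be given by Proposition \ref{main}. Then (a) and (b) hold.

\smallskip
To prove (c), consider the disjoint closed sets
\[
A_i=\{(y,y')\in Q\times Q:u_i(y_i,y'_i)\le-\tfrac12\},\quad
B_i=\{(y,y')\in Q\times Q:u_i(y_i,y'_i)\ge\tfrac12\}.
\]
Suppose that their traces on $X\times X$ form an inessential family. By compactness, for some $n$ there are partitions $\Pi_1,\dots,\Pi_n$ in $X\times X$ between the first $n$ pairs with empty intersection. Choose continuous functions $\psi_i$ on $X\times X$ with zero set $\Pi_i$ which equal $-1$ on the trace of $A_i$ and $1$ on the trace of $B_i$. By Tietze's theorem we extend them to $Q\times Q$ so that $\psi_i=-1$ on $A_i$ and $\psi_i=1$ on $B_i$. Since $X$ is compact, it has a neighborhood $U$ in $Q$ such that
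\begin{equation}\label{nozero}
\psi_1,\dots,\psi_n\text{ have no common zero in }U\times U.
\end{equation}

Take $L\ge n$ and $H$ as in $(*)$, and let $M$ be as in Section 2. For $(v,v',z)\in M$ define $\alpha(v,z),\beta(v)\in Y$ by
\[
\alpha(v,z)_i=\bigl(R_i(v^{(i)},z_i),0\bigr),\qquad\beta(v)_i=(0,v^{(i)})\qquad(i\le n),
\]
all other coordinates being $0$. Put
\[
\Psi_i(v,v',z)=\psi_i\bigl(H(\alpha(v,z),v),\,H(\beta(v),v')\bigr),\qquad i\le n.
\]
By \eqref{eval}, $u_i(\alpha(v,z)_i,\beta(v)_i)=z_i(e)$. The map $H$ moves each coordinate a distance at most $1$. So the argument of $\psi_i$ lies in $B_i$ if $z_i(e)=1$, and in $A_i$ if $z_i(e)=-1$. Therefore Lemma \ref{BU} applies, and all the $\Psi_i$ vanish on the orbit of some point $(v,v',z)$.

By \eqref{inv}, the point $\alpha_{g'}=\alpha(gv,(g,g')z)$ depends only on $g'$. The point $\beta_g=\beta(gv)$ depends only on $g$. Thus
\begin{equation}\label{orbit}
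\psi_i\bigl(H(\alpha_{g'},gv),\,H(\beta_g,g'v')\bigr)=0\quad\text{for all }i\le n\text{ and }g,g'\in G_L.
\end{equation}
By $(*)$, for each fixed $g'$ we have $H(\alpha_{g'},gv)\in U$ for more than half of the elements $g$. Likewise, for each fixed $g$ we have $H(\beta_g,g'v')\in U$ for more than half of the elements $g'$. So each of these two conditions holds on more than half of $G_L\times G_L$, and some pair $(g,g')$ satisfies both. For this pair \eqref{orbit} contradicts \eqref{nozero}. This proves (c).

\smallskip
Finally, suppose $X$ were a $C$-space. By Proposition \ref{known}(b), $X\times X$ would be a $C$-space and hence weakly infinite-dimensional \cite{ag}, contrary to (c). So $X$ is not a $C$-space, and $\mathcal C(X)$ has an infinite branch. The construction in Section 3, implication $(c)\Rightarrow(a)$, turns this branch into the sequence required in (d). \qed

\section{Some corollaries}

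Since the compactum of Theorem \ref{B} is not a $C$-space, the other selection characterizations of property $C$ fail for it as well. The following statement is immediate from \cite[Theorem 1.3]{us} and \cite[Theorem 1.2]{va}, whose terminology we use.

\begin{corollary}
There is a weakly infinite-dimensional compactum $X$ which admits
\begin{enumerate}
\item[(a)] a strongly lsc map with aspherical values and no continuous selection;
\item[(b)] an lsc map $\phi$ into the closed convex subsets of a Banach space, and a decreasing $Z$-sequence $\{F_n\}$ of closed sets for $\phi$, such that no continuous selection for $\phi$ avoids any $F_n$.
\end{enumerate}
\end{corollary}

Our example also separates property $C$ from all of Fedorchuk's classes at once.

\begin{corollary}
The class of compacta which are $m$-$C$-spaces for every $m$ is strictly larger than the class of compacta with property $C$. For no $m\ge2$ is the class of compact $m$-$C$-spaces closed under finite products.
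\end{corollary}

\begin{proof}
Every $m$-$C$-compactum with $m\ge2$ is weakly infinite-dimensional \cite{fe}. So both assertions follow from Theorem \ref{B}.
\end{proof}

The projection $X\times X\to X$ shows that the theorem of Hattori and Yamada, Proposition \ref{known}(b), has no analogue for weak infinite-dimensionality.

\begin{corollary}
There is an open map of a strongly infinite-dimensional compactum onto a weakly infinite-dimensional compactum, all of whose fibers are weakly infinite-dimensional.
\end{corollary}

Two related questions are not settled here. We do not know whether every weakly infinite-dimensional compactum is a $3$-$C$-space. Nor do we know whether a compactum must have property $C$ if its product with every weakly infinite-dimensional compactum is weakly infinite-dimensional.

\end{document}
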